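\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\lf}{\lfloor}
\newcommand{\rf}{\rfloor}
\newcommand{\eps}{\varepsilon}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Null}{\operatorname{Null}}
\newcommand{\Adj}{\operatorname{Adj}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Div}{\operatorname{div}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
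\newtheorem{cor}[thm]{Corollary}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Lower Bounds for Seshadri Constants of K\"ahler Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a K\"ahler class on a compact K\"ahler manifold, we bound the Seshadri constant at an arbitrary point from below, using only the dimension, the volumes of the subvarieties through the point, and an upper bound for the canonical class. As an application, we extend the numerical form of the effective very ampleness theorem of Demailly and Siu from ample line bundles to all K\"ahler classes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All manifolds in this paper are complex and connected. A subvariety is an irreducible closed analytic subset of positive dimension.
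\vspace*{12pt}

A basic problem in complex geometry is to decide how positive a polarization is near a given point, knowing only intersection numbers. Let $X$ be a compact K\"ahler manifold of dimension $n$, let $\alpha$ be a K\"ahler class, and let $\sigma:\widetilde X\to X$ be the blow-up of a point $x$, with exceptional divisor $E$. The local positivity of $\alpha$ is measured by the Seshadri constant
\[
\eps(\alpha,x)=\sup\{t\geq 0\mid \sigma^*\alpha-tE\text{ is nef}\}.
\]
It equals the minimum of $(\alpha^{\dim Z}\cdot Z/\mult_xZ)^{1/\dim Z}$ over all subvarieties $Z\ni x$ \cite{Tos16}. Hence it is at most
\[
\nu(\alpha,x):=\inf_{Z\ni x}\,(\alpha^{\dim Z}\cdot Z)^{1/\dim Z}.
\]
For the class of an ample line bundle, $\nu\geq 1$ automatically.

There is no reverse inequality in general. In Miranda's examples \cite[Example 5.2.1]{Laz04}, curves of degree one have arbitrarily large multiplicity. For line bundles there are two classical ways around this. The first is to move the point.

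\begin{thm}[\cite{EKL95}]\label{thm:EKL}
Let $L$ be an ample line bundle on a projective manifold of dimension $n$. Then $\eps(L,x)\geq 1/n$ at a very general point $x$.
\end{thm}

The second is to add the canonical class. This works at every point, and it is the approach suggested by Fujita's conjecture.

\begin{thm}[\cite{Dem93,Siu96}]\label{thm:DS}
Let $n,s\in\mathbb N$. There is a number $m_0$, depending only on $n$ and $s$, with the following property. Assume that
\begin{itemize}
\item $X$ is a projective manifold of dimension $n$,
\item $L$ is an ample line bundle on $X$, and
\item $m\geq m_0$ is an integer.
\end{itemize}
Then $2K_X+mL$ generates $s$-jets at every point. In particular, $\eps(K_X+\frac m2L,x)\geq \frac s2$ for all $x\in X$.
\end{thm}

More precise results on Seshadri constants of adjoint line bundles can be found in \cite{BS11,Ros26}.

The last assertion of Theorem \ref{thm:DS} makes sense for any K\"ahler class, once integrality is replaced by the condition $\nu\geq 1$. Its proofs do not carry over, because they produce global sections. Rational approximation does not help either: $X$ need not be projective, and even when it is, the estimates degenerate as the denominators grow. To our knowledge, the question whether such a bound holds for K\"ahler classes has been open in dimension at least three, already for ample $\bR$-divisors on projective manifolds. We answer it affirmatively. Put
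\[
C_n:=20(2n+1)^n\quad\text{and}\quad \delta_n:=2^{-n}C_n^{1-n}.
\]

\begin{thm}\label{thm:main}
Assume that
\begin{itemize}
\item $X$ is a compact K\"ahler manifold of dimension $n$,
\item $\alpha$ is a K\"ahler class on $X$, and
\item $\tau\geq 0$ is a real number such that $\tau\alpha-K_X$ is nef.
\end{itemize}
Then for every $x\in X$, writing $\nu=\nu(\alpha,x)$, we have
\[
\eps(\alpha,x)\ \geq\ \delta_n\min\Big\{\nu,\ \big(\nu/\tau^{\,n-1}\big)^{1/n}\Big\}.
\]
In particular, if $-K_X$ is nef, then $\delta_n\,\nu(\alpha,x)\leq\eps(\alpha,x)\leq\nu(\alpha,x)$.
\end{thm}

Thus on Calabi--Yau and hyperk\"ahler manifolds, projective or not, the volumes of subvarieties determine all Seshadri constants up to a factor depending only on the dimension. For adjoint classes we obtain the following counterpart of Theorem \ref{thm:DS}.

\begin{thm}\label{thm:adjoint}
Assume that
\begin{itemize}
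\item $X$ is a compact K\"ahler manifold of dimension $n$,
\item $\alpha$ is a K\"ahler class with $\alpha^{\dim Z}\cdot Z\geq 1$ for all subvarieties $Z\subseteq X$, and
\item $m\geq 2n+1$ is a real number.
\end{itemize}
Then $K_X+m\alpha$ is a K\"ahler class, and
\[
\eps(K_X+m\alpha,x)\geq\delta_n(m-2n)^{1/n}\quad\text{for all }x\in X.
\]
\end{thm}

The K\"ahler property here is known from the cone theorem \cite{CH20,HP24,Ou25}; the new assertion is the estimate. It implies that the Lelong numbers of the closed positive currents in $\alpha$ are bounded in terms of $n$, $\alpha^n$ and $K_X\cdot\alpha^{n-1}$ (see Appendix \ref{sec:appendix}).

\begin{rem}
We have made no attempt to optimize $\delta_n$, and we make no claim about Fujita's conjecture itself. In the non-projective case we rely on Ou's characterization of uniruled compact K\"ahler manifolds \cite{Ou25}. It enters only through Lemma \ref{lem:psef}. When $X$ is projective, it can be replaced by \cite{BDPP13}.
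\end{rem}

\noindent\textbf{Description of the proof.}
We show that the Seshadri constant is nearly computed by a subvariety of bounded multiplicity. Such a subvariety will be found as a log canonical centre of a singularity type carried by the class $c\alpha$. We call it a \emph{centre of cost $c$}; see Definition \ref{def:centre}. In the following statements $X,\alpha,\tau$ are as in Theorem \ref{thm:main}, and $x\in X$ is any point.

\begin{lthm}[Boundedness of multiplicity]\label{thm:A}
Suppose that $\eps(\alpha,x)=1$. Let $W\ni x$ be a $k$-dimensional centre of cost $c$ with $\alpha^k\cdot W\leq 2\mult_xW$. Then
\[
\mult_xW\leq 2(2q)^{n-k},\quad\text{where }q=\lceil 2\tau+2c+5n\rceil.
\]
\end{lthm}

\begin{lthm}[Boundedness of cost]\label{thm:B}
Suppose that $\eps(\alpha,x)=1$ and $\alpha^n>2$. Then there is a centre $W\ni x$ of cost at most $2(2n+1)^n(1+\tau)$ with $\alpha^{\dim W}\cdot W\leq 2\mult_xW$.
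\end{lthm}

\begin{lthm}\label{thm:C}
Write $\eps=\eps(\alpha,x)$. There is a subvariety $W\ni x$, of some dimension $k$, such that
\[
\alpha^k\cdot W\leq 2\eps^k\mult_xW\quad\text{and}\quad \mult_xW\leq\big(C_n(1+\tau\eps)\big)^{n-k}.
\]
\end{lthm}

Everything rests on one estimate, Proposition \ref{prop:conductor}. It bounds the conductor of a general local curve section of a centre by global intersection numbers. The steps are as follows:
\begin{itemize}
\item Proposition \ref{prop:conductor} $\implies$ Theorem \ref{thm:A}, because a curve of large multiplicity in a smooth space has a large conductor; see \S\ref{sec:mult}.
\item Proposition \ref{prop:conductor}, applied to a component of the null locus of $\sigma^*\alpha-E$, $\implies$ Theorem \ref{thm:B}; see \S\ref{sec:cost}.
\item Theorem \ref{thm:A} $+$ Theorem \ref{thm:B} $\implies$ Theorem \ref{thm:C} $\implies$ Theorem \ref{thm:main}; see \S\ref{sec:seshadri}.
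\end{itemize}

Cutting down log canonical centres is the method of Angehrn and Siu \cite{AS95}. Helmke \cite{Hel97} bounded the multiplicity of a minimal centre of a pair which is log canonical at $x$. His bound does not apply here, because we cut at the general point of a subvariety and have no control of the pair at $x$. The idea of turning a component of a null locus into a centre is due to Takayama \cite{Tak08} and, for K\"ahler classes, to Cao and H\"oring \cite{CH20}. Proposition \ref{prop:subadj} and Lemma \ref{lem:psef} are variants of results in \cite{Kaw98,CH20,HP24}.

\section{Preliminaries}

\textbf{Notation and conventions.}
In this section $X$ is a compact K\"ahler manifold.
\begin{enumerate}
\item A \emph{class} is an element of $H^{1,1}(X,\bR)$. We use the same symbol for a divisor and its class. We omit pull-backs of classes when there is no ambiguity.

\item A \emph{model} of $X$ is a composition $\pi:Y\to X$ of blow-ups along smooth centres. It is a projective morphism. For a K\"ahler class $\omega$ on $X$, there are arbitrarily small effective exceptional $\bR$-divisors $G$ such that $\omega-G$ is K\"ahler on $Y$. Models are always chosen so that the exceptional divisors, together with all divisors under consideration, have simple normal crossings.

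\item A \emph{resolution} of a subvariety $W$ is a desingularization $W'\to W$ obtained by blow-ups. So $W'$ is K\"ahler, and it is projective over $W$.

\item A prime divisor $P$ on a model $Y$ \emph{lies over} a subvariety $V\subseteq X$ if $\pi(P)\supseteq V$.

\item By \emph{relative vanishing} we mean the following analytic form of the Kawamata--Viehweg theorem \cite{Nak87}. Let $g:M\to U$ be a projective morphism from a manifold, $T$ a Cartier divisor, and $\Delta$ a simple normal crossing $\bR$-divisor with coefficients in $[0,1)$. If $T-K_M-\Delta$ is $g$-ample, then $R^ig_*\cO_M(T)=0$ for $i>0$.
\end{enumerate}

\subsection{Positivity of $(1,1)$-classes}
The \emph{null locus} $\Null(\theta)$ of a nef class $\theta$ is the union of the subvarieties $Z$ with $\theta^{\dim Z}\cdot Z=0$.

\begin{thm}\label{thm:known}
Let $n=\dim X$, and let $\theta,\theta'$ be classes on $X$.
\begin{enumerate}
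\item \textup{(\cite{DP04,Pop16})} If $\theta,\theta'$ are nef and $\theta^n>n\,\theta^{n-1}\cdot\theta'$, then $\theta-\theta'$ is big.
\item \textup{(\cite[Theorem 3.17]{Bou04}, \cite[Theorem 1.1]{CT15})} If $\theta$ is nef and big, then $\Null(\theta)$ is a proper analytic subset, and $\theta$ contains a K\"ahler current with analytic singularities exactly along it. In particular, $\Null(\theta)$ is empty only if $\theta$ is K\"ahler.
\item \textup{(\cite[Th\'eor\`eme 2]{Pau98})} Suppose that $\theta$ is the sum of the class of a smooth semipositive form and an effective simple normal crossing $\bR$-divisor. If $\theta$ is nef on each component of that divisor, then $\theta$ is nef.
\end{enumerate}
\end{thm}

\subsection{Divisors in a class and their centres}

\begin{defn}[$\theta$-divisors]
Let $\theta$ be a class on $X$. A \emph{$\theta$-divisor} is an effective $\bR$-divisor $D$ on a model $\pi:Y\to X$ such that $\theta-D$ is nef on $Y$. It is \emph{strict} if $\theta-D$ is K\"ahler; in that case $-D$ is $\pi$-ample. We put
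\[
B_D:=D-K_{Y/X}\quad\text{and}\quad \cJ(D):=\pi_*\cO_Y(-\lf B_D\rf)\subseteq\cO_X.
\]
\end{defn}

Every big class $\theta$ has a $\theta$-divisor with rational coefficients. To get one, resolve the singularities of a K\"ahler current with analytic singularities \cite{Dem92}.

\begin{defn}[Centres]\label{def:centre}
Let $D$ be a $\theta$-divisor and $V\subseteq X$ a subvariety.
\begin{itemize}
\item $D$ is \emph{klt along $V$} if all prime divisors over $V$ have coefficient less than $1$ in $B_D$.
\item $D$ has \emph{centre $W$ along $V$} if exactly one prime divisor $F$ over $V$ has coefficient at least $1$ in $B_D$, this coefficient equals $1$, and $\pi(F)=W$. We then call $F$ the \emph{place} of $D$, and put
\[
\Adj(D):=\pi_*\cO_Y(-\lf B_D\rf+F)\subseteq\cO_X.
\]
\end{itemize}
Given a K\"ahler class $\alpha$ and $c\geq 0$, we say that $W$ is a \emph{centre of cost $c$} if it is the centre, along some subvariety, of a strict $c\alpha$-divisor. It is then also a centre of any larger cost.
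\end{defn}

The two conditions and the two ideals do not change when $D$ is pulled back to a higher model. If $D$ is strict, then adding a small effective exceptional divisor to its pull-back restores strictness. This does not change $\lf B_D\rf$ or the centre. So we can always move a strict divisor with a centre to a higher model.

\begin{lemma}\label{lem:null}
Let $\theta$ be nef and big. Then there is a $\theta$-divisor whose support maps onto $\Null(\theta)$. Every irreducible component $Z$ of $\Null(\theta)$ satisfies $\theta^{\dim Z}\cdot Z=0$.
\end{lemma}

\begin{proof}
For the first claim, resolve the current in Theorem \ref{thm:known}(2). Suppose that $\theta^{\dim Z}\cdot Z>0$. By Theorem \ref{thm:known}(1) and (2) on a resolution of $Z$, the null subvarieties contained in $Z$ lie in a proper analytic subset of $Z$. The remaining null subvarieties lie in the other components of $\Null(\theta)$. So a general point of $Z$ lies on no null subvariety, which is absurd.
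\end{proof}

\begin{lemma}[Tie breaking]\label{lem:tie}
Let $D_i$ be a $\theta_i$-divisor for $i=0,1$, both on the same model, and let $\omega$ be a K\"ahler class on $X$. Assume that $D_0$ is klt along $V$, and that some component of $D_1$ lies over $V$. Let $s>0$ be the least number such that $D_0+sD_1$ is not klt along $V$. Then there are $0<s'\leq s$ and $G\geq 0$ such that
\[
D_0+s'D_1+G
\]
is a strict $(\theta_0+s'\theta_1+\omega)$-divisor with a centre along $V$. Its place is a component of $D_1$ and has coefficient $1$ in $B_{D_0+sD_1}$.
\end{lemma}

\begin{proof}
Choose a small $G\geq 0$, supported on $D_1$ and the exceptional divisors, such that $\omega-G$ is K\"ahler. This condition is open, so the coefficients of $G$ can be taken general. For a component $P$ of $D_1$ over $V$, let $t_P$ be the value of $t$ at which $P$ has coefficient $1$ in $B_{D_0+G+tD_1}$. The numbers $t_P$ are distinct, and we let $s'$ be the smallest. As $G$ is small, the minimum is attained by a divisor which computes $s$.
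\end{proof}

\subsection{Subadjunction}\label{sec:subadj}
We need the following positivity theorem in rank one.

\begin{thm}[{\cite{PT18}, \cite[Theorem 21.1]{HPS18}}]\label{thm:HPS}
Let $f:M\to U$ be a projective surjective morphism of manifolds. Let $(\cL,h)$ be a line bundle with a singular metric of semipositive curvature and trivial multiplier ideal. Then the fibrewise $L^2$ metric extends to a singular metric of semipositive curvature on $f_*(\omega_{M/U}\otimes\cL)$.
\end{thm}

Let $D$ be a strict $\theta$-divisor with centre $W$ and place $F$, and write $B=B_D$. Let $W'\to W$ be a resolution. After moving $D$ to a higher model, we may assume that the induced map $f:F\to W'$ is holomorphic. It is projective. Put
\[
R:=(\lf B\rf-F)|_F.
\]
For a prime divisor $P\subset W'$, let $b_P$ be the least integer $b$ such that $b\,f^*P\geq R$ along all components of $f^*P$ which dominate $P$. Put $\Delta:=\sum b_PP$.

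\begin{prop}\label{prop:subadj}
In this situation the following hold:
\begin{enumerate}
\item The components of $R$ which dominate $W$ have non-positive coefficients.
\item If $P$ maps onto a divisor in $W$, then $b_P\geq 0$.
\item The class $(K_X+\theta)|_{W'}-K_{W'}-\Delta$ is pseudo-effective.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) holds because every prime divisor over $W$ other than $F$ has coefficient less than $1$ in $B$. We have
\begin{equation}\label{eq:floor}
-\lf B\rf=K_{Y/X}+\{B\}-D,
\end{equation}
so $R^1\pi_*\cO_Y(-\lf B\rf)=0$ by relative vanishing. Hence $\Adj(D)$ surjects onto $\pi_*\cO_F(-R)$, which is therefore an ideal of $\cO_W$. By (1), this ideal is trivial at a general point. It follows that $f$ has connected fibres, and that $\cM:=f_*\cO_F(-R)$ is a rank one sheaf of meromorphic functions on $W'$. Its double dual is $\cO_{W'}(-\Delta)$.

Over a general point of a divisor in $W$, the map $W'\to W$ is finite. There the local sections of $\cM$ push forward to sections of $\cO_W$, so they are holomorphic. This gives (2).

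For (3), put $\gamma=(K_X+\theta)|_{W'}-K_{W'}$ and $\cL=\cO_F(-R)\otimes\omega_{F/W'}^{-1}$. By \eqref{eq:floor} and adjunction,
\[
c_1(\cL)=\{B\}|_F+(\theta-D)|_F-f^*\gamma.
\]
Choose a K\"ahler form $\eta$ in $(\theta-D)|_F$ and a smooth form $\gamma_0$ in $\gamma$. By the $\partial\bar\partial$-lemma, $\cL$ has a singular metric $h$ with curvature $[\{B\}|_F]+\eta-f^*\gamma_0$. Its multiplier ideal is trivial. Let $H$ be the fibrewise $L^2$ metric which $h$ induces on $\cM=f_*(\omega_{F/W'}\otimes\cL)$.

On a ball $U\subset W'$, write $\gamma_0=dd^cu$. Then $he^{-u\circ f}$ has semipositive curvature, and it induces the metric $He^{-u}$. By Theorem \ref{thm:HPS}, the curvature of $H$ is at least $-\gamma_0$ wherever $\cM$ is locally free. Plurisubharmonic functions extend across analytic sets of codimension two. Therefore $\gamma-\Delta$ is pseudo-effective.
\end{proof}

\subsection{Pseudo-effective threshold of the canonical class}

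\begin{lemma}\label{lem:psef}
Let $M$ be a compact K\"ahler manifold of dimension at most $n$, and let $\beta$ be a nef class on $M$. Assume that all curves of $\beta$-degree less than $1$ lie in one proper analytic subset. Then $K_M+2n\beta$ is pseudo-effective.
\end{lemma}

\begin{proof}
We may replace $M$ by a model. So we may assume that its maximal rationally connected fibration $M\to Q$ is holomorphic, with $Q$ a compact K\"ahler manifold which is not uniruled. By \cite{Ou25}, a compact K\"ahler manifold which is not uniruled has pseudo-effective canonical class. So $K_Q$ is pseudo-effective, and we may assume that $\dim Q<\dim M$.

A general fibre $S$ is projective and simply connected, and $H^0(S,\Omega_S^2)=0$. In particular $\beta|_S$ is the class of a nef $\bR$-divisor. Suppose that $K_S+2n\beta|_S$ is not pseudo-effective. By \cite{BDPP13}, there is a covering family of curves $C\subset S$ with $-K_S\cdot C>2n\,\beta\cdot C$. By the Miyaoka--Mori theorem \cite[Theorem II.5.8]{Kol96}, each point of $C$ lies on a rational curve of $\beta$-degree at most
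\[
2\dim S\cdot\frac{\beta\cdot C}{-K_S\cdot C}<1.
\]
These curves cover $S$, contrary to the assumption.

Now \cite[Theorem 5.2]{CH20} says the following. Consider a fibration of compact K\"ahler manifolds whose general fibre is simply connected and has no holomorphic $2$-forms. If the sum of the relative canonical class and a K\"ahler class is pseudo-effective on the general fibre, then it is pseudo-effective. Hence $K_{M/Q}+2n\beta+\omega$ is pseudo-effective for every K\"ahler class $\omega$. Add $K_Q$ and let $\omega\to 0$.
\end{proof}

\section{Boundedness}

We keep the hypotheses of Theorem \ref{thm:main} and fix $x\in X$. When $n=1$ we have $\eps=\nu=\deg\alpha$, and all our statements are clear. So we assume that $n\geq 2$.

Until \S\ref{sec:seshadri} we also assume that $\eps(\alpha,x)=1$. Then
\[
N:=\sigma^*\alpha-E
\]
is nef but not K\"ahler. All models and resolutions are chosen to map to $\widetilde X$, and $E$ also denotes its total pull-back.

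For a subvariety $W\ni x$ of dimension $k$ we write $\mu_W=\mult_xW$. Since $\alpha$ is trivial on $E$, on any resolution $W'$ of $W$ we have
\begin{equation}\label{eq:numbers}
N^{k-1}\cdot\alpha=\alpha^k\cdot W,\qquad N^{k-1}\cdot E=\mu_W,\qquad N^k=\alpha^k\cdot W-\mu_W.
\end{equation}

\subsection{Boundedness of the conductor}\label{sec:conductor}
Let $W\ni x$ be a subvariety of dimension $k$, with a resolution $W'$. Write $E|_{W'}=\sum e_iE_i$, with $E_i$ prime, and put $d_i=N^{k-1}\cdot E_i$. Thus $\sum e_id_i=\mu_W$. The $E_i$ with $d_i>0$ are the strict transforms of the components of $E$ on the normalization of the strict transform of $W$ in $\widetilde X$.

Choose local coordinates at $x$ and general linear forms $\ell_1,\dots,\ell_{k-1}$ in them. Over a neighbourhood of $x$ we have $\Div(\ell_j)=E+H_j$, where the $H_j$ are general members of a base point free system. Near $E$, their intersection on $W'$ is a smooth curve $\Gamma$. It meets $E_i$ transversally in $d_i$ general points. Put
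\[
\cA_W:=\prod_{p\in\Gamma\cap E}\cO_{\Gamma,p},
\]
and let $\res_W:\cO_{X,x}\to\cA_W$ be the restriction map. For an integer $j\geq 0$, the ideal $\fm_x^j\cA_W$ has colength $j\mu_W$.

\begin{prop}\label{prop:conductor}
Let $W\ni x$ be the centre of a strict $c\alpha$-divisor $D$, and let $k=\dim W$. Use the notation of \S\ref{sec:subadj}, and write $b_i=b_{E_i}$. Then:
\begin{enumerate}
\item $b_i\geq-(k-1)e_i$ whenever $d_i>0$.
\item $\res_W(\Adj(D)_x)$ contains an ideal of $\cA_W$ of colength at most
\[
(\tau+c+2n)\,\alpha^k\cdot W+(k-1)\mu_W.
\]
\end{enumerate}
\end{prop}

\begin{proof}
\textit{Step 1.} In this step we lift functions from $\Gamma$ to $X$. We work over a small neighbourhood of $x$. Put
\[
T:=-\lf B\rf+F-(k-1)E\ \sim\ K_{Y/X}+F+\sum_{j=1}^{k-1}H_j+\{B\}-D.
\]
Let $\Lambda_0=F$ and $\Lambda_j=\Lambda_{j-1}\cap H_j$. By Bertini's theorem these are smooth and transversal to $\{B\}$ and $E$. Moreover $\Lambda_{k-1}=f^{-1}(\Gamma)$. Consider the restriction maps
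\[
\cO_Y(T)\to\cO_{\Lambda_0}(T)\to\dots\to\cO_{\Lambda_{k-1}}(T).
\]
The divisors $H_j$ are $\pi$-nef and $-D$ is $\pi$-ample. So by adjunction, each kernel is the sum of the canonical divisor of the source, the restriction of $\{B\}$, and a relatively ample divisor. By relative vanishing, all these maps remain surjective after applying $\pi_*$.

Let $g$ be a tuple of meromorphic germs on $\Gamma$, with order at least $b_i+(k-1)e_i$ at each point $p\in\Gamma\cap E_i$. The point $p$ is general on $E_i$. So by Proposition \ref{prop:subadj}(1) and the definition of $b_i$, we have $b_if^*E_i\geq R$ over a neighbourhood of $p$. Hence $f^*g$ is a section of $\cO_{\Lambda_{k-1}}(T)$ near the fibre over $x$. It lifts to an element
\[
h\in(\pi_*\cO_Y(T))_x\subseteq\Adj(D)_x,
\]
and $\res_W(h)=g$.

In particular every such $g$ is holomorphic, which proves (1). These tuples form an ideal of $\cA_W$ of colength
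\[
\sum b_id_i+(k-1)\mu_W.
\]

\textit{Step 2.} We check that Lemma \ref{lem:psef} applies to $W'$ and $\alpha$. The effective $1$-cycles on $X$ of $\alpha$-degree at most $1$ form finitely many compact irreducible families \cite{Fuj78}, and the degree is constant in each family. Hence the curves of degree less than $1$ sweep out a closed analytic subset of $X$. This subset does not contain $x$, because $\eps(\alpha,x)=1$. So it does not contain $W$.

The curves on $W'$ of degree less than $1$ lie in the preimage of this subset or in the exceptional locus of $W'\to W$. Therefore $K_{W'}+2n\alpha$ is pseudo-effective.

\textit{Step 3.} Add this class and the nef class $\tau\alpha-K_X$ to the class in Proposition \ref{prop:subadj}(3). We find that
\[
(\tau+c+2n)\alpha-\Delta
\]
is pseudo-effective on $W'$. We intersect it with $N^{k-1}$.

Let $P$ be a prime divisor on $W'$ which is not one of the $E_i$. If $P$ maps onto a divisor in $W$, then $b_P\geq 0$. Otherwise its image in $\widetilde X$ has dimension less than $k-1$, and $N^{k-1}\cdot P=0$. So by \eqref{eq:numbers},
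\[
\sum b_id_i\leq N^{k-1}\cdot\Delta\leq(\tau+c+2n)\,\alpha^k\cdot W.
\]
Together with Step 1, this proves (2).
\end{proof}

\subsection{Boundedness of multiplicity}\label{sec:mult}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:A}}]
By Proposition \ref{prop:conductor}(2) and the assumption $\alpha^k\cdot W\leq 2\mu_W$, the cokernel of $\res_W$ has dimension at most $q\mu_W$. The space $\cA_W/\fm_x^{2q}\cA_W$ has dimension $2q\mu_W$. So the image of $\cO_{X,x}$ in it has dimension at least $q\mu_W$.

On the other hand, $\res_W$ kills $\ell_1,\dots,\ell_{k-1}$. So this image is spanned by the monomials of degree less than $2q$ in $n-k+1$ variables. Hence $q\mu_W\leq(2q)^{n-k+1}$.
\end{proof}

\subsection{Boundedness of cost}\label{sec:cost}
In this subsection we assume that $\alpha^n>2$. Then $N^n>0$, so $N$ is nef and big but not K\"ahler. Fix an irreducible component $\widetilde V$ of $\Null(N)$.

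By Lemma \ref{lem:null}, the top power of $N$ vanishes on $\widetilde V$. It is positive on the subvarieties contained in $E$ and on those disjoint from $E$. So $\widetilde V$ is the strict transform of a subvariety $V\ni x$. Writing $l=\dim V$, we get from \eqref{eq:numbers} that
\begin{equation}\label{eq:V}
\alpha^l\cdot V=\mu_V.
\end{equation}

Let $\Theta$ be an $N$-divisor whose support maps onto $\Null(N)$. Then $E+\Theta$ is an $\alpha$-divisor. Some of its components lie over $V$. Each of them maps exactly onto $V$, since $\widetilde V$ is a component of $\Null(N)$.

We call a pair $(W,c)$ \emph{admissible} if either $(W,c)=(X,0)$, or $W$ is the centre along $V$ of a strict $c\alpha$-divisor. In both cases $W\supseteq V$. We say that $h\in\cO_{X,x}$ has \emph{order at least $j$ on $W$} if $\ord h\geq j\ord\fm_x$ along every non-constant arc in $W$ through $x$.

The first lemma creates a high order of vanishing along $W$, while keeping the new singularities inside $W$.

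\begin{lemma}\label{lem:raise}
Let $(W,c)$ be admissible, let $k=\dim W$, and assume that $\alpha^k\cdot W>2\mu_W$. Let $r$ be a positive integer. Then there is a $(c+2nr)\alpha$-divisor $D'$ with the following properties:
\begin{enumerate}
\item Every prime divisor over $V$ with coefficient at least $1$ in $B_{D'}$ maps onto a proper subvariety of $W$.
\item For every real $\kappa\geq 0$, each element of $\cJ(D'+\kappa E)_x$ has order at least $\lf(2n+1)r+\kappa\rf-n+1$ on $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Step 1.} Let $W'$ be a resolution of $W$. By \eqref{eq:numbers} and the assumption,
\[
(2n+1)N^k>\tfrac{2n+1}{2}\,\alpha^k\cdot W>k\,N^{k-1}\cdot\alpha
\]
on $W'$. So by Theorem \ref{thm:known}(1), the class
\[
(2n+1)N-\alpha=2n\alpha-(2n+1)E
\]
is big on $W'$. After replacing $W'$ by a model, we obtain a $\mathbb Q$-divisor $G$ on $W'$ such that
\[
G\geq(2n+1)rE\quad\text{and}\quad 2nr\alpha-G\ \text{is nef}.
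\]

If $W=X$, we take $W'$ to be a model of $\widetilde X$ and put $D'=G$. Then (1) is trivial. Part (2) holds because the exceptional divisor of $\sigma$ has coefficient $n-1$ in the relative canonical divisor.

From now on, $W$ is the centre along $V$ of a strict $c\alpha$-divisor $D$ on $Y$. We use the notation $F,f,B,R$ of \S\ref{sec:subadj}, and put $\beta=c\alpha-D$. This is a K\"ahler class on $Y$.

\textit{Step 2.} In this step we extend $f^*G$ from $F$ to the ambient space. The class $\xi=\frac12\beta+2nr\alpha$ is K\"ahler on $Y$, and $\xi|_F-f^*G$ is nef. Choose an integer $a>0$ such that $aG$ is integral and $\xi-\frac1aF$ is K\"ahler. Let $\fc\subset\cO_Y$ be the ideal of the subspace $af^*G\subset F$. Locally it is generated by a regular sequence of length two, whose first member is an equation of $F$.

Consider the blow-up of $\fc$, with exceptional Cartier divisor $\Xi_0$. The pull-back of $F$ to it is $F_0+\Xi_0$. Here $F_0$ is a Cartier divisor mapping isomorphically to $F$, and $\Xi_0|_{F_0}=af^*G$.

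Let $\rho:Y_1\to Y$ be a model which dominates this blow-up and is an isomorphism outside the zero set of $\fc$. Let $\Xi$ be the pull-back of $\Xi_0$, and let $F_1$ be the strict transform of $F$. Then
\[
\xi-\tfrac1a\Xi=\rho^*\big(\xi-\tfrac1aF\big)+\tfrac1a(\rho^*F-\Xi).
\]
The divisor $\rho^*F-\Xi$ is effective, and its components map into $F_0\cong F$. On each of them, $\xi-\frac1a\Xi$ is the pull-back of the nef class $\xi|_F-f^*G$. So $\xi-\frac1a\Xi$ is nef by Theorem \ref{thm:known}(3).

\textit{Step 3.} Choose a $\rho$-exceptional divisor $G_1\geq 0$ such that $\frac12\beta-G_1$ is K\"ahler. Then choose $0<\delta<1$ such that $\frac12\beta-G_1+\delta F_1$ is still K\"ahler. Put
\[
D':=\rho^*D+\tfrac1a\Xi+G_1-\delta F_1.
\]
This is effective, since $F$ has coefficient at least $1$ in $D$. By Step 2, it is a $(c+2nr)\alpha$-divisor.

The coefficient of $F_1$ in $B_{D'}$ is $1-\delta$. The other divisors which are not $\rho$-exceptional have the same coefficients as in $B$. The $\rho$-exceptional divisors map into the image of $\Supp G$, which is a proper subset of $W$. This proves (1).

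\textit{Step 4.} It remains to prove (2). Let $h\in\cJ(D'+\kappa E)_x$, and put $j_0=\lf(2n+1)r+\kappa\rf$. We may assume that $h|_W$ is not identically zero near $x$. Write $B_1=\rho^*B-K_{Y_1/Y}$. Over a neighbourhood of $x$,
\[
\Div(h)\geq\big\lf B_1-F_1+\tfrac1a\Xi+\kappa E\big\rf,
\]
and the right hand side does not involve $F_1$.

Restrict this inequality to $F_1$ and push it forward to $F$. By adjunction, $(B_1-F_1)|_{F_1}$ pushes forward to $(B-F)|_F$. Also $\frac1a\Xi|_{F_1}$ pushes forward to $f^*G$. Therefore
\[
\Div(h|_F)\geq\big\lf(B-F)|_F+f^*G+\kappa E\big\rf\geq R+j_0E.
\]
By the definition of $b_i$ and Proposition \ref{prop:conductor}(1), whenever $d_i>0$ we get
\[
\ord_{E_i}(h|_{W'})\geq b_i+j_0e_i\geq(j_0-n+1)e_i.
\]
So $h$ defines a section of $\cO(-(j_0-n+1)E)$ on the normalization of the strict transform of $W$ in $\widetilde X$. Every arc in $W$ lifts to this normalization after a finite base change. This proves (2).
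\end{proof}

We now show that a bounded value of $r$ forces a smaller centre to appear.

\begin{prop}\label{prop:cut}
Let $(W,c)$ be admissible with $\alpha^{\dim W}\cdot W>2\mu_W$. Put $r=\lf\tau+c\rf+4n+1$. Then there is an admissible pair $(W_1,\,c+2nr+1)$ with $W_1\subsetneq W$.
\end{prop}

\begin{proof}
Let $D'$ be given by Lemma \ref{lem:raise}.

\textit{Step 1.} Suppose that $D'$ is not klt along $V$. Apply Lemma \ref{lem:tie} with $D_0=0$, $D_1=D'$ and $\omega=\alpha$; here $s\leq 1$. We obtain a strict $(c+2nr+1)\alpha$-divisor with a centre $W_1$ along $V$. Its place has coefficient at least $1$ in $B_{D'}$. So $W_1\subsetneq W$ by Lemma \ref{lem:raise}(1), and we are done.

\textit{Step 2.} Suppose now that $D'$ is klt along $V$. We will reach a contradiction. Apply Lemma \ref{lem:tie} with $D_0=D'$, $D_1=E+\Theta$ and $\omega=\alpha$. For some $\kappa>0$ and $G'\geq 0$, we obtain a strict $c''\alpha$-divisor
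\[
D''=D'+\kappa(E+\Theta)+G',\qquad c''=c+2nr+\kappa+1,
\]
with a centre along $V$. Its place is a component of $E+\Theta$ over $V$, so the centre is $V$ itself. We have no bound for $\kappa$, but it will cancel.

The place of $D''$ is not a component of $E$, so it has coefficient less than $1$ in $B_{D'+\kappa E}$. Since also $D''\geq D'+\kappa E$, we get
\[
\Adj(D'')\subseteq\cJ(D'+\kappa E).
\]

\textit{Step 3.} Put $j=\lf(2n+1)r+\kappa\rf-n+1$. The branches of the curve section of $V$ are arcs in $W$. So Lemma \ref{lem:raise}(2) gives
\[
\res_V(\Adj(D'')_x)\subseteq\fm_x^j\cA_V,
\]
and the ideal on the right has colength $j\mu_V$. Compare this with Proposition \ref{prop:conductor}(2) for $D''$, and use \eqref{eq:V}. After dividing by $\mu_V$, we obtain
\[
(2n+1)r+\kappa-n<j\leq\tau+c''+2n+l-1\leq\tau+c+2nr+\kappa+3n.
\]
Thus $r<\tau+c+4n$, contrary to the choice of $r$.
\end{proof}

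\begin{proof}[\textbf{Proof of Theorem \ref{thm:B}}]
Start with $(X,0)$, and apply Proposition \ref{prop:cut} as long as its hypothesis holds. It holds at the start because $\alpha^n>2$. The dimension drops at each step, and all the centres contain $V$. So after at most $n-1$ steps we reach a centre $W\ni x$ with $\alpha^{\dim W}\cdot W\leq 2\mu_W$.

To bound its cost, consider $u=\tau+c+4n+2$. Initially $u\leq 2(2n+1)(1+\tau)$. At each step $r\leq u-1$, so $u$ is replaced by
\[
u+2nr+1\leq(2n+1)u.
\]
Hence the final cost is at most $2(2n+1)^n(1+\tau)$.
\end{proof}

\subsection{Boundedness of Seshadri constants}\label{sec:seshadri}
We now drop the normalization $\eps(\alpha,x)=1$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:C}}]
Replacing $(\alpha,\tau)$ by $(\alpha/\eps,\tau\eps)$, we may assume that $\eps=1$. If $\alpha^n\leq 2$, take $W=X$. Otherwise take the centre $W$ of Theorem \ref{thm:B}. It has dimension $k<n$ and cost $c\leq 2(2n+1)^n(1+\tau)$. Since $n\geq 2$,
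\[
q=\lceil 2\tau+2c+5n\rceil\leq 5(2n+1)^n(1+\tau).
\]
Theorem \ref{thm:A} gives $\mu_W\leq(4q)^{n-k}\leq(C_n(1+\tau))^{n-k}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
Let $W$ be as in Theorem \ref{thm:C}. Since $(n-k)/k\leq n-1$,
\[
\nu\leq(\alpha^k\cdot W)^{1/k}\leq 2\eps\big(C_n(1+\tau\eps)\big)^{n-1}.
\]
If $\tau\eps\leq 1$, this gives $\eps\geq\delta_n\nu$. If $\tau\eps>1$, it gives $\eps^n\geq\delta_n\nu/\tau^{n-1}$, and we conclude because $\delta_n\leq 1$. When $-K_X$ is nef we can take $\tau=0$, so that the first case applies.
\end{proof}

\appendix
\section{Adjoint classes}\label{sec:appendix}

Here we deduce Theorem \ref{thm:adjoint} and give an application to currents. Let $X$ be a compact K\"ahler manifold of dimension $n$. Let $\alpha$ be a K\"ahler class such that $\alpha^{\dim Z}\cdot Z\geq 1$ for all subvarieties $Z$.

\subsection{Seshadri constants of adjoint classes}
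The next lemma follows from the cone theorem of Hacon and P\u aun \cite{HP24} combined with \cite{Ou25}. We include a proof, following the strategy of \cite{CH20}, since all the tools are at hand.

\begin{lemma}\label{lem:nef}
The class $K_X+2n\alpha$ is nef.
\end{lemma}

\begin{proof}
Suppose not. Then there is $\lambda>2n$ such that $\theta=K_X+\lambda\alpha$ is nef but not K\"ahler. It is big by Lemma \ref{lem:psef}. Let $V$ be a component of $\Null(\theta)$, and let $l=\dim V$.

Fix $\eta>0$. By Lemmas \ref{lem:null} and \ref{lem:tie}, for some $\kappa>0$ there is a strict $(\kappa\theta+\eta\alpha)$-divisor with centre $V$. By Proposition \ref{prop:subadj}(3) and Lemma \ref{lem:psef}, the class
\[
(\kappa+1)\theta+(\eta-\lambda+2n)\alpha-\Delta
\]
is pseudo-effective on a resolution of $V$.

Let $a$ be the largest integer such that $\theta^a\cdot\alpha^{l-a}\cdot V>0$. Then $0\leq a<l$. Intersect the class above with $\theta^a\cdot\alpha^{l-1-a}$. The term involving $\theta$ vanishes. The intersection with $\Delta$ is non-negative by Proposition \ref{prop:subadj}(2). Hence $\eta-\lambda+2n\geq 0$, which is false for small $\eta$.
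\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:adjoint}}]
Put $\theta=K_X+m\alpha$. By Lemma \ref{lem:nef}, the class $\theta-(m-2n)\alpha$ is nef. So $\theta$ is K\"ahler, and $\nu(\theta,x)\geq m-2n\geq 1$ for all $x$. Moreover $\theta-K_X$ is nef. Apply Theorem \ref{thm:main} to $\theta$ with $\tau=1$.
\end{proof}

\subsection{Lelong numbers}
For an ample line bundle, a bound of the following kind comes from Matsusaka's big theorem in the form of Koll\'ar and Matsusaka; see \cite[\S 10.2]{Laz04}.

\begin{cor}
Assume that $n\geq 2$, $\alpha^n\leq v$ and $K_X\cdot\alpha^{n-1}\leq w$. Then all Lelong numbers of all closed positive currents in the class $\alpha$ are at most
\[
\big((w+(2n+1)v)/\delta_n\big)^{n-1}.
\]
\end{cor}

\begin{proof}
Put $\theta=K_X+(2n+1)\alpha$, and suppose that a closed positive current in $\alpha$ has Lelong number $\lambda$ at $x$. On $\widetilde X$, the class $\alpha-\lambda E$ is pseudo-effective. The class $\theta-\delta_nE$ is nef by Theorem \ref{thm:adjoint}. Therefore
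\[
0\leq(\alpha-\lambda E)\cdot(\theta-\delta_nE)^{n-1}=\alpha\cdot\theta^{n-1}-\lambda\delta_n^{n-1}.
\]
By the Khovanskii--Teissier inequalities and $\alpha^n\geq 1$,
\[
\alpha\cdot\theta^{n-1}\leq\frac{(\alpha^{n-1}\cdot\theta)^{n-1}}{(\alpha^n)^{n-2}}\leq(w+(2n+1)v)^{n-1}.\qedhere
\]
\end{proof}

\end{document}
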